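\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\Bir}{{\rm Bir}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Am}{{\rm Am}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Hev}{H^{\rm ev}}

\begin{document}

\title[Good reduction and the Jordan property]{On good reduction and the Jordan property of birational automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The varieties with non-Jordan birational automorphism group are determined, in every dimension, among those whose maximal rationally connected fibration has fibres of dimension at most three. The main step is a good reduction criterion for the product of a geometrically rational surface and a line, proved by means of quantum cohomology.
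\end{abstract}

\maketitle

\section*{Introduction}

This paper deals with finite groups of birational automorphisms.

A group is {\it Jordan} if its finite subgroups have abelian subgroups of bounded index. Popov \cite{Po}, using Zarhin's example \cite{Z}, proved that for $\dim X\leqslant 2$ the group $\Bir(X)$ fails to be Jordan exactly when $X$ is birational to the product of $\PP^1$ and an elliptic curve. Prokhorov and Shramov \cite{PS3} settled the case of threefolds.

In arbitrary dimension the problem is governed by the maximal rationally connected (MRC) fibration $X\dashrightarrow B$. The group is Jordan if $B$ is a point \cite{PS2}, \cite{B1}, or if the fibres are points \cite{PS1}. Fibres of dimension one were treated by Bandman and Zarhin \cite{BZ}. For fibres of dimension two, Shramov and Vologodsky \cite{SV} found a necessary condition for the failure of the Jordan property and asked for a description. We give a complete answer for fibres of dimension at most three, over any base.

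Say that a variety over a field $L$ has {\it birationally good reduction} at a discrete valuation $\nu$ if it is $L$-birational to the generic fibre of a smooth projective $\mathcal O_\nu$-scheme. For a smooth projective model $B$ of the MRC base, let $D(X/B)$ be the union of the finitely many prime divisors of $B$ at which the generic fibre of $X\dashrightarrow B$ does not have birationally good reduction.

\begin{main}
Let $X$ be an irreducible complex variety whose MRC fibration has fibres of dimension $\leqslant 3$. The following are equivalent{\rm:}
\begin{enumerate}
\item[\rm(a)] $\Bir(X)$ is not Jordan{\rm;}
\item[\rm(b)] $X$ is ruled, and a nonzero abelian variety acts faithfully on a smooth projective model $B$ of the MRC base, preserving $D(X/B)${\rm;}
\item[\rm(c)] $X$ is birational to $Y\times\PP^1$, where $Y$ has a dominant rational map to a nonzero abelian variety $A$ and, for some $n\geqslant 2$, is birational over $A$ to its pullback by the multiplication $[n]\colon A\to A$.
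\end{enumerate}
\end{main}

The difficulty is that $Y\times\PP^1$ may have many unrelated rulings, so a finite group acting on it need not act on $Y$. In Section~1 we show that the degenerations of a minimal surface $S$ are still visible on every birational model of $S\times\PP^1$. We use Iritani's blow-up formula \cite{I1}, \cite{I2}. The idea of extracting birational invariants from it is due to Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY}; it is applied to products with $\PP^1$ in \cite{CKPZ}. Our invariant is attached to a single degenerate fibre. Its computation was suggested by Seidel's treatment of squared Dehn twists \cite{Se}.

In Section~2 we combine this result with the Sarkisov program and Birkar's boundedness theorems to prove the Main Theorem. Fibres of dimension $\geqslant4$ are not covered.

\subsection*{\it Conventions and notation}
A {\it function field} is a finitely generated extension of $\C$, and its valuations are divisorial. An $L$-variety is {\it ruled} if it is $L$-birational to a product with $\PP^1$. Cohomology has complex coefficients unless stated otherwise, and $\Hev$ is its even part. For a conic bundle, $\alpha$ is the Brauer class of the generic conic. We put $\Am(X)=\ker(\Br L\to\Br L(X))$. For minimal surfaces over nonclosed fields we refer to \cite{Is}.

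\section{Good reduction of the product of a surface and a line}

\subsection{Unramified surfaces}

Let $S$ be a minimal geometrically rational surface over a function field $L$, with $K_S^2\leqslant4$. It is either a del Pezzo surface of Picard rank one, or a conic bundle $S\to\mathsf Q$ of Picard rank two with $8-K_S^2\geqslant4$ singular geometric fibres. Let $L_S$ be the splitting field of $\Pic(S_{\bar L})$.

The {\it cross-ratios} of $S$ are those of the ordered quadruples of singular fibres of $S\to\mathsf Q$; in the del Pezzo case we use all conic bundle structures on $S_{\bar L}$. They lie in $L_S$.

\begin{definition}
The surface $S$ is {\it unramified} at a valuation $\nu$ of $L$ if
\begin{enumerate}
\item[(U1)] $L_S/L$ is unramified at $\nu$;
\item[(U2)] the cross-ratios are units at the places above $\nu$;
\item[(U3)] in the conic bundle case, $\alpha$ is unramified along the special fibre of $\mathcal Q$.
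\end{enumerate}
Here $\mathcal Q$ is the smooth $\mathcal O_\nu$-model of $\mathsf Q$ in which the critical values remain distinct. It exists by (U1) and (U2).
\end{definition}

\begin{theorem}\label{red}
If $S\times\PP^1$ has birationally good reduction at $\nu$, then $S$ is unramified at $\nu$.
\end{theorem}

The proof occupies Subsections \ref{qc}--\ref{pf}.

\subsection{Quantum cohomology over a curve}\label{qc}

Let $f\colon X\to C$ be a morphism from a smooth projective complex variety to a smooth projective curve or to a point. We use genus zero Gromov--Witten invariants, and only those of curve classes contracted by $f$.

A {\it parameter space} is a graded subspace $P\subseteq\Hev(X)$ containing $1$, $c_1(X)$, and an ample class. Let $\tau$ be the variable point of $P$. Identify curve classes that define the same linear form $\delta$ on $P^2$. By the divisor and dimension axioms, the big quantum product $\star_\tau$ is defined over the domain $\mathcal R_P$ of series
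$$\sum\nolimits_\delta p_\delta\, Q^\delta e^{\delta(\tau)},$$
where $\delta$ is effective and $p_\delta$ is a polynomial in the components of $\tau$ of degree $\ne2$. Let $\Omega$ be an algebraic closure of its fraction field, and put
$$\mathcal A=(\Hev(X)\otimes\Omega,\star_\tau).$$
Denote by $\kappa$ the multiplication by the Euler element $c_1(X)+\sum_i(1-i)\tau_{2i}$.

Suppose that $C$ is a curve. The stacks of stable maps then lie over $C$. Their virtual classes are compatible with \'etale base change and with restriction to smooth fibres. This has two consequences.

First, let $F$ be a general fibre of $f$, possibly empty. Restriction is a homomorphism from $\mathcal A$ to $\mathcal A_F=(\Hev(F)\otimes\Omega,\star_{\tau|_F})$ commuting with $\kappa$. Here the curve classes of $F$ are pushed forward to $X$.

Second, for $e\in C$, the space $N_e=\ker(\Hev(X)\to\Hev(X\setminus X_e))$ spans an ideal of $\mathcal A$. Hence so does its orthogonal $N_e^\perp$, which is the kernel of restriction to $X_e$. Put
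$$M_e(X)=\bigl(N_e/(N_e\cap N_e^\perp)\bigr)\otimes\Omega .$$
This is the even part of the image of $H_*(X_e)\to H^*(X)\to H^*(X_e)$. It vanishes if $f$ is smooth over $e$. The action of $\kappa$ on it involves only curves in $X_e$, and depends only on $\tau|_{X_e}$ and on the restriction of $X$ to an \'etale neighbourhood of $e$.

Let $\widetilde X\to X$ be the blow-up of a smooth centre $\imath\colon Z\to X$ of pure codimension $r\geqslant2$. We use the following form of Iritani's theorem; see \cite[Theorem 5.18, Corollary 1.2, \S5.8]{I1} and \cite[\S\S2--3]{I2}. If $Z$ is disconnected, all exceptional lines are given the same Novikov variable $q$; the proof is unchanged.

After a fractional power of $q$ and its inverse are adjoined, there are an invertible formal change of variables $\tilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{r-1})$ and an isomorphism
$$\Psi\colon H^*(\widetilde X)\to H^*(X)\oplus H^*(Z)^{r-1},$$
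which is a power series in $Q$, $\tilde\tau$, and a variable $z$. Both preserve parity, and the following hold.
\begin{enumerate}
\item[(I1)] The differential of the change of variables is an isomorphism of quantum algebras preserving the Euler elements. The map $\Psi|_{z=0}$ is an isometry commuting with $\kappa$.
\item[(I2)] The values $\tau^\circ,\varsigma_j^\circ,\Psi^\circ$ at $Q=\tilde\tau=0$ are given by universal formulas. These involve only the classical decomposition of $H^*(\widetilde X)$, the maps $\imath^*$ and $\imath_*$, cup products, and the Chern classes of the normal bundle.
\item[(I3)] Let $\mathsf M$ be the direct sum of the fundamental solutions of $X$ at $\tau$ and of $Z$ at the $\varsigma_j$, normalized to be the identity at the initial point. (These are generating series of descendant invariants.) Then
$$(\Psi^\circ)^{-1}\mathsf M\,\Psi^\circ=\mathsf M'\cdot(\Psi^{-1}\Psi^\circ),$$
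where $\mathsf M'={\rm id}+O(z^{-1})$ and $\mathsf M'1=1+\tilde\tau z^{-1}+O(z^{-2})$.
\end{enumerate}
These statements remain true when the variables of noncontracted curves are set to zero and curve classes are identified as above.

\begin{lemma}\label{nat}
\begin{enumerate}
\item[\rm(i)] $\Psi$ maps $N_e(\widetilde X)$ onto $N_e(X)\oplus N_e(Z)^{r-1}$ for even $\tilde\tau$.
\item[\rm(ii)] The change of variables commutes with restriction to a general fibre.
\item[\rm(iii)] The change of variables and $\Psi$ are equivariant under every symmetry of the data in {\rm(I2)} that preserves the Gromov--Witten invariants of $X$ and $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
A formal matrix $T$ equal to the identity at the initial point has a unique factorization $T_-T_+$, with $T_-={\rm id}+O(z^{-1})$ and $T_+$ regular in $z$. Suppose that $\rho T=T'\rho$ for a constant linear map $\rho$. Then
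$$(T'_-)^{-1}\rho T_-=T'_+\rho T_+^{-1}.$$
The left side is $\rho+O(z^{-1})$ and the right side is regular in $z$. Hence both equal $\rho$, that is, $\rho$ intertwines the factors.

Apply this to (I3). For (i), take for $\rho$ the quotient by $N_e$. For (ii), take the restriction to a fibre, and for (iii) the given symmetry. In each case $\rho$ is compatible with the initial values by (I2). It is compatible with $\mathsf M$ by the properties of virtual classes recalled above, or by assumption.
\end{proof}

\begin{remark}\label{gen}
Suppose that the change of variables identifies a parameter space $\widetilde P$ with $P\times P_Z^{r-1}$. Then the components of $\tau-\tau^\circ$ and $\varsigma_j-\varsigma_j^\circ$ are independent coordinates. Distinct exponentials are linearly independent over polynomials, so $\mathcal R_{\widetilde P}$, $\mathcal R_P$, and each copy of $\mathcal R_{P_Z}$ embed in the common coefficient ring. Thus (I1) compares the algebras $\mathcal A$ of the three varieties after an extension of scalars.

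Moreover, eigenvalues of $\kappa$ belonging to different summands are different, whether they are taken on total spaces or on fibres. Indeed, adding a multiple of $1$ to the parameter of one summand shifts its eigenvalues and no others.
\end{remark}

\subsection{Two birational invariants}

Now let $X\to C$ be defined over a function field $k_0$. Spread it out over a smooth complex variety, replace it by a general member of the family, and let $\Gamma$ be the fundamental group of the base. Only finitely many varieties occur in each argument, and we use a common base for them. Take $P=\Hev(X)^\Gamma$.

Call a local factor of a finite-dimensional commutative $\Omega$-algebra {\it large} if its dimension is at least $3$.

\begin{definition}
If $C$ is a point and $\gamma\in\Gamma$, then $J_\gamma(X)\in\C$ is the trace of $\gamma$ on the sum of the large factors of $\mathcal A$.

If $C$ is a curve and $e\in C(\bar k_0)$, then $I_e(X)$ is the total multiplicity in $M_e(X)$ of those eigenvalues of $\kappa$ that occur on large factors of $\mathcal A_F$.
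\end{definition}

\begin{lemma}\label{inv}
Let $I$ be $J_\gamma$ or $I_e$. Then $I(X\times\PP^1)=2I(X)$. For varieties of relative dimension $3$ over $C$, the number $I$ is a birational invariant of the generic fibre.
\end{lemma}

\begin{proof}
By Lemma \ref{nat}(iii), the change of variables matches the spaces of $\Gamma$-invariants. Apply (I1) to $\widetilde X$ and to its general fibre. Lemma \ref{nat} and Remark \ref{gen} give
\begin{equation}\label{add}
I(\widetilde X)=I(X)+(r-1)I(Z).
\end{equation}
In relative dimension $3$ the general fibre of $Z$ has dimension $\leqslant1$. Each of its components has $\dim\Hev\leqslant2$, so $I(Z)=0$. Birational invariance follows from weak factorization over $k_0$ \cite{AKMW}. We recall that every intermediate variety of the factorization has a projective morphism to one of the two ends.

Blowing up a line in $\PP^3$ and then a fibre of the exceptional divisor gives the same variety as blowing up a point of the line and then the line. Multiply by $X$ and use \eqref{add}. This yields $2I(X\times\PP^1)=2I(X)+I(X\times\PP^1)$.
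\end{proof}

\subsection{Marked surfaces}

A {\it marking} of a smooth projective geometrically rational surface consists of a genus zero fibration and a Galois-stable set of $d$ geometric fibres $l_i+l_i'$, each a pair of $(-1)$-curves, where $d\geqslant4$ is even. Let $V_0$ be the span of the classes $l_i-l_i'$. They are pairwise orthogonal and have square $-4$.

The Weyl group $W(D_d)$ acts irreducibly on $V_0$, and we let it act trivially on $V_0^\perp$. It preserves Gromov--Witten invariants. Indeed, the surface deforms to a general blow-up of $\PP^2$, where this group is generated by permutations of points and Cremona transformations \cite{GP}. Since $d$ is even, it contains the element $w$ equal to $-1$ on $V_0$.

\begin{lemma}\label{fib}
Let the general fibre $F$ be marked, and let $P|_F$ be orthogonal to $V_0$. Then $\kappa$ acts on $V_0$ by a scalar $u\in\mathcal R_P$. There is $s\in\mathcal A_F$ with $v\star v'=(v\cdot v')s$ for all $v,v'\in V_0$, and $V_0$ lies in a large factor of $\mathcal A_F$.
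\end{lemma}

\begin{proof}
The group $W(D_d)$ acts by automorphisms of $\mathcal A_F$. By Schur's lemma invariant elements act on $V_0$ by scalars; this gives $u$. The product $v\star v'$ is fixed by $w$, hence by the whole group. An invariant bilinear form on $V_0$ is unique up to a scalar; this gives $s$.

For $v\in V_0$, choose $v'\perp v$ with $v'\cdot v'=1$. Then $s\star v=v'\star(v'\star v)=0$, so $v$ is nilpotent. Hence $W(D_d)$ acts trivially modulo the nilradical and fixes all idempotents. One primitive idempotent therefore acts on $V_0$ as the identity.
\end{proof}

Let $S$ be a marked surface over $k_0(C)$. A smooth projective model $Y\to C$ of $S$ is {\it admissible} if
$$P(Y)=\{\tau\in\Hev(Y)^\Gamma\mid \tau|_F\perp V_0\}$$
contains an ample class. It is {\it resonant} at $e$ if, for this parameter space, $u$ is an eigenvalue of $\kappa$ on $M_e(Y)$.

\begin{lemma}\label{res}
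Resonance at $e$ does not depend on the admissible model. It is unchanged by blowing up a closed point of $S$ outside the marked fibres.
\end{lemma}

\begin{proof}
Consider the blow-up $\widetilde Y$ of an admissible model in a smooth centre $Z$ that misses the marked fibres of $S$. It is admissible. By Lemma \ref{nat}(iii), the change of variables and the map $\Psi$ for the blow-up of $F$ are $w$-equivariant, with $w$ acting trivially on $H^*(Z\cap F)$.

By Lemma \ref{nat}(ii) and $\Gamma$-equivariance, $P(\widetilde Y)$ is then identified with the product of $P(Y)$ and copies of $\Hev(Z)^\Gamma$. Since $V_0$ is the $(-1)$-eigenspace of $w$, the two eigenvalues $u$ correspond. By Lemma \ref{nat}(i) and Remark \ref{gen}, $u$ has the same multiplicity in $M_e(\widetilde Y)$ and in $M_e(Y)$.

Two admissible models of $S$ are joined by a weak factorization with vertical centres. Each intermediate variety is projective over one of the ends, with a relatively ample vertical exceptional divisor; so it is admissible. This proves the first claim. For the second, make the closure of the point smooth by vertical blow-ups, and then blow it up.
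\end{proof}

\begin{lemma}\label{key}
Let $e\in C(k_0)$. The following conic bundles over the $x$-line, marked by all their singular fibres, have admissible models resonant at $e${\rm:}
\begin{enumerate}
\item[\rm(i)] $y^2-z^2=x(x-1)(x-\lambda)$, with singular fibres over $0,\lambda,1,\infty$, where $\lambda\in k_0(C)^*$ vanishes at $e${\rm;}
\item[\rm(ii)] $y^2-az^2=cp(x)$, with singular fibres over the roots of $p$. Here $a\in k_0$ is not a square, $c$ is a uniformizer at $e$, and $p\in\mathcal O_e[x]$ is monic of even degree $d\geqslant4$ with separable reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it The model.} Near $e$, construct a blow-up $W$ of $\PP^1\times C$ as follows. Let $\Delta_1,\dots,\Delta_d$ denote the branches of the curve of critical values.

In (i), separate the sections $0$ and $\lambda$ by ${\rm ord}_e\lambda$ blow-ups. Then $W_e$ is a chain whose ends meet $\Delta_1,\Delta_2$ and $\Delta_3,\Delta_4$ respectively. Put $\Delta=\sum\Delta_i$.

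In (ii), blow up the $d$ points where the $\Delta_i$ meet the fibre. Then $W_e=E_0+\dots+E_d$, where $E_0$ is the strict transform and $\Delta_i$ meets only $E_i$. Put $\Delta=E_0+\sum\Delta_i$.

In both cases $\Delta$ is smooth, and the divisor of the right side of the equation is $\Delta$ modulo $2$. So the equation defines a conic bundle $\pi$ over $W$ with smooth total space and discriminant $\Delta$. The involution $\iota\colon z\mapsto-z$ exchanges the components of every singular conic. Complete this to a smooth projective $\iota$-equivariant model $Y$. An $\iota$-invariant ample divisor shows that $Y$ is admissible.

{\it The local algebra.} Let $\mathcal B=\Hev(Y_e)\otimes\Omega$. It is the even cohomology of the preimage of a small disc around $e$. The evaluation maps over this disc are proper, so $\mathcal B$ carries the quantum product. By the decomposition theorem, the kernel of the homomorphism $\mathcal B\to\mathcal A_F$ is $M_e=M_e(Y)$.

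By the Leray spectral sequence of $\pi$, the $\iota$-anti-invariant part of $H^*(Y_e)$ is $H^{*-2}(\Delta\cap W_e)$. Let $v_i$ be the difference of the two components of $\pi^{-1}(\Delta_i)$. Then
$$\mathcal B^-=\langle v_1,\dots,v_d\rangle\oplus M_e^-,$$
and the first summand maps isomorphically to $V_0\otimes\Omega$. In (i), $M_e^-=0$. In (ii), $M_e^-=H^{*-2}(E_0)\otimes\Omega$ has dimension two, and an element of $\Gamma$ changing the sign of $\sqrt a$ acts on it by $-1$.

The space $P(Y)$ is $\iota$-stable. An anti-invariant element of it vanishes on $F$. Its restriction to $Y_e$ is therefore a $\Gamma$-invariant element of $M_e^-$, hence zero. Thus $\iota$ fixes $\tau|_{Y_e}$ and the Novikov variables of curves in $Y_e$. Consequently it commutes with $\kappa$ on $\mathcal B$.

{\it Resonance.} Suppose that $u$ is not an eigenvalue on $M_e$. Then the generalized $u$-eigenspace $R\subseteq\mathcal B$ is an ideal that embeds in $\mathcal A_F$, and $R^-$ maps onto $V_0\otimes\Omega$. Put $U=R^-\cap\langle v_1,\dots,v_d\rangle$. Its dimension is $4$ in (i), and at least $d-2\geqslant2$ in (ii).

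By Lemma \ref{fib}, the squares $v\star v$ with $v\in U$ lie on one line in $R$. Hence the quadratic forms
$$\phi_E(v)=(v\star v,\pi^*E),\qquad E\text{ a component of }W_e,$$
are all proportional on $U$.

Extend to $\Omega$ the valuation of $\mathcal R_P$ given by the ample degree in $Q$. Modulo its maximal ideal $\star$ is the cup product, so
$$\phi_E\Bigl(\sum x_iv_i\Bigr)\equiv-4\sum(\Delta_i\cdot E)\,x_i^2 .$$
These reduced forms are proportional on the reduction of $U$, which has the same dimension as $U$. In (i) they include multiples of $x_1^2+x_2^2$ and $x_3^2+x_4^2$, a contradiction. In (ii) they include multiples of all the $x_i^2$. Two of the $x_i$ are independent on any subspace of dimension $\geqslant2$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{red}}\label{pf}

Let $X'$ be a threefold birational to $S\times\PP^1$ with smooth projective reduction at $\nu$. Let $V\subseteq\Pic(S_{\bar L})\otimes\C$ be the orthogonal of the Galois invariants. It is spanned by the spaces $V_0$ of the quadruples of fibres that define cross-ratios. For conic bundles this is clear. For del Pezzo surfaces it follows from the irreducibility of $K_S^\perp$ under the Weyl group.

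{\it Condition} (U1). Take $k_0=L$. By Lemma \ref{inv}, $J_\gamma(X')=2J_\gamma(S)$. If $\gamma$ acts trivially on $\Hev(X')$, then $J_\gamma(S)=J_1(S)$. As $\gamma$ has finite order on $H^*(S)$, it acts trivially on the large factors of $S$. They contain $V$ by Lemma \ref{fib}. Hence $L_S$ lies in the splitting field of $\Hev(X')$, which is unramified at $\nu$ by smooth proper base change.

{\it A test for the other conditions.} Write $L=k_0(C)$ so that $\nu$ is given by a point $e$ of the curve $C$. Let $Y\to C$ be a smooth projective model of $S$. By Lemma \ref{inv}, $2I_e(Y)=I_e(Y\times\PP^1)=0$.

Let $L_1=k_1(C_1)$ be a finite extension of $L$, \'etale at a point $e_1\in C_1(k_1)$ above $e$. Mark $S_{L_1}$ by singular fibres of one of the conic bundles under consideration. We claim that
\begin{quote}
$(*)$ the generic conic and the marked critical values of $S_{L_1}$ cannot be those of a surface $S'$ from Lemma \ref{key}.
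\end{quote}

Suppose that they are. At a marked point, both conic bundles correspond to hereditary orders of reduced discriminant of valuation one in the same quaternion algebra. Such orders are conjugate over the completion. By weak approximation for the unit group of the algebra, there is a birational map $S_{L_1}\dashrightarrow S'$ that is an isomorphism near the marked fibres.

Let $Y_1\to Y$ be a resolution of the base change of $Y$, unmodified near the fibre over $e_1$. It is admissible, and $P(Y_1)$ contains the pullback of $\Hev(Y)^\Gamma$. By Lemmas \ref{res} and \ref{key}, $Y_1$ is resonant at $e_1$.

The eigenvalue $u$ and the characteristic polynomial of $\kappa$ on $M_{e_1}(Y_1)$ involve only classes of curves in the fibre over $e_1$. The pullback of an ample class of $Y$ is ample on this fibre. So we may specialize the parameters to those pulled back from $Y$. It follows that the eigenvalue of $\kappa$ on $V_0$ occurs in $M_e(Y)$. By Lemma \ref{fib}, $I_e(Y)>0$. This contradiction proves $(*)$.

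{\it Condition} (U2). If it fails, then, after reordering a quadruple, its cross-ratio $\lambda$ has positive valuation. By (U1) we may take $L_1\supseteq L_S$. The generic conic then splits. This contradicts $(*)$ for Lemma \ref{key}(i).

{\it Condition} (U3). Suppose that it fails. Replace $L$ by $L(\mathsf Q)$, with the valuation given by the special fibre of $\mathcal Q$. The extensions of fields and of residue fields are regular, so all assumptions persist. Thus we may assume $\mathcal Q=\PP^1_{\mathcal O_\nu}$, with no critical value specializing to $\infty$.

Let $p(x)$ be the monic polynomial of the critical values. Let $L^h$ be the henselization, $\ell\subset L^h$ a coefficient field containing $k_0$, and $\varpi$ a uniformizer. By Faddeev's exact sequence and (U1), over $L^h(x)$ we have
$$\alpha=(a,\varpi)+\beta+\sum\nolimits_j{\rm cor}_{\ell_jL^h/L^h}(a_j,x-x_j).$$
Here $a\in\ell^*$, $\beta\in\Br\ell$, the $x_j$ represent the Galois orbits of roots of $p$, $L^h(x_j)=\ell_jL^h$, and $a_j\in\ell_j^*$. The residue along the special fibre is $a$, so $a$ is not a square.

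Over a complete discretely valued field, a quaternion algebra with nontrivial residue $a$ is split by $\sqrt a$. Hence $\beta+\sum{\rm cor}(a_j,x-\bar x_j)$ vanishes over $\ell(\sqrt a)(x)$. The $\bar x_j$ are distinct points. Taking residues, we see that $\sqrt a$ splits every $a_j$, and then also $\beta$. So $\sqrt a$ splits $\alpha$, that is, $\alpha=(a,g)$ for some $g\in L^h(x)^*$.

Removing norms from $g$ gives $\alpha=(a,cp_1)$. Here $p_1\mid p$ is the monic polynomial of the points where $\alpha$ ramifies, and $c$ is a uniformizer. At a root $x_j$ of $p/p_1$ the components of the fibre are rational over $L^h(x_j)$, so $(a,cp_1(x_j))=0$. As $p_1(x_j)$ is a unit, $a$ is a square in $\ell_j$. Therefore $p/p_1$ is a norm, and $\alpha=(a,cp)$. Since $\alpha$ is unramified at $\infty$, the degree of $p$ is even.

All of this holds over a finite subextension $L_1\subset L^h$ containing $\ell$. This contradicts $(*)$ for Lemma \ref{key}(ii), and completes the proof. \qed

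\subsection{Surfaces of degree at least five}\label{rich}

For these surfaces we use the classification of Elagin, Schneider, and Shinder \cite[Theorems 1.8, 1.12, Example 5.15]{ESS}. The {\it atoms} of a del Pezzo surface or conic bundle with $K_S^2\geqslant5$ are pairs $(L_j,\alpha_j)$, with $L_j/L$ finite and $\alpha_j\in\Br L_j$. An atom is nontrivial if $\alpha_j\ne0$. Atoms are compatible with algebraic field extensions. Two such surfaces are birational if and only if they have the same nontrivial atoms.

A nonrational surface of this kind is birational to one in the following list, where we give all atoms that can be nontrivial:
\begin{enumerate}
\item[(1)] a Severi--Brauer surface or a product of two conics: pairs $(L,\alpha_j)$;
\item[(2)] a form of $\PP^1\times\PP^1$ of Picard rank one: $(L_2,\beta)$ and $(L,{\rm cor}\,\beta)$;
\item[(3)] a sextic del Pezzo surface of Picard rank one: $(L_2,\beta_2)$ and $(L_3,\beta_3)$.
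\end{enumerate}
In (2) and (3), $[L_i:L]=i$. In all cases $6\alpha_j=0$ and $\alpha_j\in\Am(S_{L_j})$. In (2), $2\beta=0$ and $\Am(S)=\langle{\rm cor}\,\beta\rangle$. In (3), $\Am(S)=0$.

\begin{lemma}\label{red5}
If $S\times\PP^1$ has birationally good reduction at $\nu$, then $L_j$ and $\alpha_j$ are unramified over $\nu$ for every nontrivial atom of $S$.
\end{lemma}

\begin{proof}
Let $X'$ be as in Subsection \ref{pf}. For every extension $L'/L$ we have $\Am(S_{L'})=\Am(X'_{L'})$, and this group is the image of the Galois invariants of $\Pic(X'_{\bar L})$.

Suppose that $L_j$ is ramified. Having prime degree, it is linearly disjoint from the splitting field of $\Pic(X'_{\bar L})$. Hence $\alpha_j$ is the restriction of an element of $\Am(S)$. This is impossible in (3). It is impossible in (2) as well, since ${\rm res}\,{\rm cor}\,\beta=\beta+\beta^\sigma\neq\beta$, where $\sigma$ is the conjugation.

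The residue of $\alpha_j$ vanishes over the function field of the special fibre of $X'$. This fibre is geometrically integral, so the residue is zero.
\end{proof}

\section{Finite groups of birational automorphisms}

\subsection{Surfaces that do not degenerate along orbits}

Let $\mathbb G$ be an abelian variety acting on a smooth complex variety $U$, or the group $\Gm$ over a function field acting on $U=\Gm$. We allow ourselves to compose the action with a multiplication $[r]\colon\mathbb G\to\mathbb G$.

For suitable $r$, the action lifts to any given finite \'etale cover of $U$, since $[r]$ acts on the geometric fundamental group of $\mathbb G$ as multiplication by $r$. The lift commutes with deck transformations.

\begin{lemma}\label{hom}
Let $S$ be a minimal geometrically rational surface over the function field of $U$, with $K_S^2\leqslant4$. Suppose that it is unramified at every prime divisor of $U$.
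\begin{enumerate}
\item[\rm(i)] In the del Pezzo case, the action lifts to a model of $S$.
\item[\rm(ii)] In the conic bundle case, it lifts to a smooth model $W\to U$ of $\mathsf Q$ such that $\alpha\in\Br W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By purity, the normalization $U'$ of $U$ in $L_S$ is \'etale. Lift the action to $U'$. The cross-ratios are morphisms $U'\to\PP^1\setminus\{0,1,\infty\}$, so they are constant on orbits. Thus they lie in the field $L_0=L_S^{\mathbb G}$, which is Galois-stable and algebraically closed in $L_S$.

(i) Over $L_S$ the surface is the blow-up of at least five rational points of $\PP^2$. Make the first four the standard frame. The coordinates of the others are then expressed through cross-ratios in the pencils of lines through the first two. So $S_{L_S}$ is defined over $L_0$. The scheme of isomorphisms between two del Pezzo surfaces of degree $\leqslant4$ is finite. Hence the descent datum is also defined over $L_0$, and it commutes with $\mathbb G$.

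(ii) Put three critical values at $0,1,\infty$. All critical values then become disjoint $\mathbb G$-stable sections of $\PP^1\times U'\to U'$. The descent datum permutes them, so it is regular and commutes with $\mathbb G$. Let $W$ be the quotient of their complement by the Galois group. By (U3) and purity, $\alpha\in\Br W$.
\end{proof}

By Rosenlicht's theorem and Hilbert's Theorem 90, a variety with a nontrivial $\Gm$-action is ruled.

\begin{lemma}\label{con}
Let $\Gm$ act nontrivially on the base of a conic bundle, preserving the ramification divisor of $\alpha$. Then the total space is ruled.
\end{lemma}

\begin{proof}
The generic orbit is ${\rm Spec}\,L'[s^{\pm1}]$, and $\alpha$ is unramified on it. So $\alpha=\alpha_0+(a,s)$ with $\alpha_0\in\Br L'$ and $a\in L'^*$. If $a$ is a square, the conic is defined over $L'$, and we are done. Otherwise $\sqrt a$ splits $\alpha$ over $L'((s))$, hence splits $\alpha_0$. Then the total space is birational to $y^2-az^2=bs$ for some $b\in L'^*$, which is rational over $L'$.
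\end{proof}

\begin{lemma}\label{gm}
Let $V\dashrightarrow\PP^1_L$ be a fibration whose generic fibre is a geometrically rational surface with birationally good reduction at every closed point of $\Gm$. Then $V$ is ruled.
\end{lemma}

\begin{proof}
Let $S$ be a minimal model of the generic fibre. If $K_S^2\leqslant4$, apply Theorem \ref{red} and Lemmas \ref{hom} and \ref{con}. If $S$ is rational there is nothing to prove. So let $S$ be in the list of Subsection \ref{rich}. It is a form of a complex del Pezzo surface $S_0$.

By \cite{CGR}, there is a finite subgroup $\Phi\subset{\rm Aut}(S_0)$ such that every form of $S_0$ over an extension of $\C$ is a twist by a $\Phi$-torsor. Apply this over the henselization $L(t)^h$ at $t=0$.

Restriction from $\Gm$ to $L(t)^h$ is an equivalence on finite \'etale covers, and is bijective on the Brauer groups of these covers. So the torsor extends to $\Gm$. Let $S'$ be the generic fibre of the corresponding twisted family. Its total space carries a nontrivial $\Gm$-action and is ruled.

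By Lemma \ref{red5}, the nontrivial atoms of $S$ and $S'$ are unramified over $\Gm$. They agree over $L(t)^h$, hence they agree. Therefore $S$ and $S'$ are birational.
\end{proof}

\subsection{A bound on the number of degenerations}

In this and the next subsection, $L=\C(B)$ with $B$ not uniruled, and $V$ is a geometrically rationally connected threefold over $L$. For a conic bundle, $\Delta$ denotes the ramification divisor of $\alpha$ on whichever model of the base is being considered.

Fix a Mori fibre space birational to a complex model of $V$. By the Sarkisov program \cite{HM2}, \cite[Theorem 4.28]{BLZ}, any other is joined to it by links. If a link starting from $X_1\to Z_1$ has base $T$ with $\dim T<\dim Z_1$, then $\rho(Z_1/T)=1$. Moreover, the general fibre of $X_1\to T$ is isomorphic in codimension one to a terminal weak Fano variety \cite[\S3.A]{BLZ}.

All these varieties are of klt type and have MRC base $B$. By \cite{HM1} they are proper over a dense open subset of $B$. So we may pass to generic fibres over $B$. Let $V_0\to Z_0$ be the fixed Mori fibre space over $L$.

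\begin{lemma}\label{link}
Let $L\subsetneq L'\subsetneq L(V)$ define a fibration with geometrically rationally connected generic fibre. Then there is a Mori fibre space $V'\to Z'$ birational to $V$, with $L'\subseteq L(Z')$, of one of the following kinds{\rm:}
\begin{enumerate}
\item[\rm(i)] $V_0\to Z_0${\rm;}
\item[\rm(ii)] $Z'$ is a curve, and $V'_{\bar L}$ is isomorphic in codimension one to a terminal weak Fano threefold{\rm;}
\item[\rm(iii)] $Z'$ is a surface with a base point free divisor $H$ such that $H^2\leqslant36$ and $(4K_{Z'}+\Delta)\cdot H<0$, and $L'$ is not constant on the components of a general member of $|H|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Run the minimal model program over a model of $L'$, and join the result to $V_0\to Z_0$ by links. If $L'$ stays in the function field of the base throughout, we get (i). Otherwise let $V'\to Z'$ be the last space before this first fails, and let $T$ be the base of the next link. Then $L'\not\subseteq L(T)$, so $\dim T<\dim Z'$. If $Z'$ is a curve, we get (ii).

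Let $Z'$ be a surface. If $T$ is a curve, the generic fibre of $V'\to T$ is a weak del Pezzo surface. Its conic bundle has at most $7$ singular fibres. Take for $H$ the pullback of $-K_T$.

If $T$ is a point, then $\rho(Z')=1$, and $Z'$ has Du Val singularities by \cite[Theorem 1.2.7]{MP}. So it is a del Pezzo surface; take $H=-2K_{Z'}$. For the conic bundle $\pi\colon V'\to Z'$ we have $\pi_*K_{V'}^2\equiv-4K_{Z'}-\Delta'$, where the degeneration curve $\Delta'$ contains $\Delta$. A multiple of $-K_{V'}$ is mobile and big, so $K_{V'}^2\cdot\pi^*H>0$. This gives (iii).
\end{proof}

We use the following case of Birkar's theorem \cite[Theorem 1.3]{B2}. Consider projective $\frac12$-lc pairs $(Z,\Theta)$ of fixed dimension with a contraction to $\PP^1$ with fibre $F$. Assume that $-K_Z$ is big over $\PP^1$, and that $K_Z+\Theta\sim_{\bf Q}hF$ with $h$ bounded above. Then the varieties $Z$, together with the components of $\Theta$ of coefficient $\geqslant\frac14$, form a bounded family.

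Adding half of a general fibre to $\Theta$, we see that the maps to $\PP^1$ are bounded too. By generic smoothness and Noetherian induction,
\begin{quote}
$(**)$ outside a bounded number of geometric points of $\PP^1$, both $Z$ and the union of these components are smooth over $\PP^1$.
\end{quote}

\begin{lemma}\label{bound}
There is $N=N(V)$ with the following property. Let the generic fibre $S$ of a map $V\dashrightarrow\PP^1_L$ be birational to a smooth geometrically rational surface with $K^2>0$. Then $S$ has birationally good reduction outside at most $N$ geometric points.
\end{lemma}

\begin{proof}
Apply Lemma \ref{link} to $L'=L(t)$. Suppose first that $Z'$ is a curve, so that $Z'=\PP^1$. Case (i) gives one fixed fibration. In case (ii), take a general member of $|-mK|$ on the weak Fano model, divide it by $m\gg0$, and apply $(**)$ to its transform on $V'$.

Now let $Z'$ be a surface. In case (i), let $H$ be a fixed very ample divisor on $Z_0$. Pass to a smooth model $Z$ over $Z'$ on which $t$ is a morphism and $\Delta$ has simple normal crossings. The general fibre $F$ of $t$ is rational, and $H\cdot F\geqslant1$.

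We have $\Delta\cdot F\leqslant7$. Indeed, a relatively minimal conic bundle with $K^2\leqslant0$ is birationally rigid, and so is not birational to a surface with $K^2>0$ \cite{Is}.

Put $\Theta=\frac14\Delta+sH'$, where $H'\sim_{\bf Q}H$ is general with small coefficients and $s\in(0,2]$ is defined by $(K_Z+\Theta)\cdot F=0$. The pair is $\frac12$-lc. On its minimal model $Z''$ over $\PP^1$ we have $K_{Z''}+\Theta''\sim_{\bf Q}hF$, and $K_Z+\Theta-hF$ is ${\bf Q}$-linearly equivalent to an effective divisor. Intersecting with $H$ gives
$$h\,(F\cdot H)\leqslant(K_Z+\tfrac14\Delta)\cdot H+2H^2 .$$
Thus $h$ is bounded above. By $(**)$, over an open set $U\subseteq\PP^1$ with bounded complement, $Z''$ is smooth and $\Delta$ is \'etale.

Consider the ternary form of the generic conic. At each prime divisor of $Z''_U$ it is similar to an integral form whose discriminant has valuation $1$ on $\Delta$ and $0$ elsewhere. These lattices glue to a reflexive, hence locally free, sheaf with a quadratic form valued in a line bundle. We get a conic bundle over $Z''_U$ with discriminant $\Delta$. As $\Delta$ is \'etale over $U$, this conic bundle is smooth and projective over $U$.
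\end{proof}

\subsection{Large finite groups}

\begin{lemma}\label{fano}
There is a constant $c\geqslant2$ with the following property. Let $(Z,\Theta)$ be a $\frac12$-lc pair of dimension $\leqslant3$ over an extension of $\C$, with $4\Theta$ integral and $-(K_Z+\Theta)$ ample. If it has an automorphism $g$ of finite order $>c$, then it has a nontrivial $\Gm$-action.
\end{lemma}

\begin{proof}
These pairs are geometrically bounded by \cite{B1}. So a bounded multiple of $-(K_Z+\Theta)$ embeds them with bounded degree. The group $G$ of linear transformations of the space of sections that preserve the pair is then defined by equations of bounded degree.

The natural linearization of $g$ has finite order, so it lies in a split maximal torus $T$ of the general linear group. By B\'ezout's theorem, $G\cap T$ has a bounded number of components. If the order of $g$ exceeds this number, the split torus $(G\cap T)^0$ acts nontrivially on $Z$.
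\end{proof}

\begin{lemma}\label{ruled}
If $\Bir(V)$ has finite subgroups of unbounded order, then $V$ is ruled.
\end{lemma}

\begin{proof}
By \cite{PS2} and \cite{B1}, finite subgroups of $\Bir(V)$ have abelian subgroups of bounded index and rank. So there are cyclic subgroups $G$ of arbitrarily large order. Regularize $G$ and run the equivariant minimal model program. This gives a $G$-Mori fibre space $V'\to Z$.

Assume that $V$ is not ruled. By Lemma \ref{fano}, applied to the generic fibre, the kernel of $G$ on $Z$ has order $\leqslant c$. It remains to bound the image.

{\it Curves.} Consider any $G$-equivariant fibration of $V$ over a curve, with generic fibre as in Lemma \ref{bound}. Let $n$ be the order of the image of $G$ on the curve, and suppose that $n>\max(c,N)$. Then the curve is $\PP^1$, and the image acts by $t\mapsto\zeta t$. The set of points without birationally good reduction is stable and has fewer than $n$ elements. So it lies in $\{0,\infty\}$, and $V$ is ruled by Lemma \ref{gm}. Hence $n$ is bounded. This settles the case $\dim Z\leqslant1$.

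{\it Surfaces.} Let $\dim Z=2$. Pass to a smooth $G$-model on which $\Delta$ has simple normal crossings, and run the equivariant program for $K_Z+\frac14\Delta$.

If it ends with a log del Pezzo surface, the image of $G$ has order $\leqslant c$ by Lemmas \ref{fano} and \ref{con}. If it ends with a fibration over a curve, the same lemmas bound the subgroup acting fibrewise. In this case $\Delta$ has degree $\leqslant7$ on the fibres, so the image on the curve is bounded by the previous step.

Finally, let $K_Z+\frac14\Delta$ be pseudo-effective. This remains true on higher models, where the divisor differs from its pullback by an effective exceptional divisor. Apply Lemma \ref{link} to $L'=L(Z)$. Only case (i) is possible, so $L(Z)=L(Z_0)$, and $(Z,\alpha)$ is birationally independent of $G$.

The nef log canonical divisor of the minimal model pulls back to the positive part of the Zariski decomposition of $K+\frac14\Delta$ on every high model. Hence birational maps preserving $\alpha$ are crepant. They act regularly on the terminalization $(Z^t,\Theta)$ of the minimal model.

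The automorphisms of this pair acting trivially on the geometric Picard group form a linear algebraic group. Suppose that it has a connected one-dimensional subgroup. On an equivariant resolution, the closures of general orbits are fibres of a ruling, and they meet the crepant boundary transversally in at most two points. As the pair is klt, $K+\Theta$ is negative on them, contrary to nefness. So this group is finite. Minkowski's theorem now bounds the image of $G$.

In every case $|G|$ is bounded, a contradiction.
\end{proof}

The same conclusion holds for conics by Lemma \ref{fano}, and for geometrically rational surfaces by \cite{SV}.

\subsection{Jordan groups}

We now prove the Main Theorem. Let $L$ be the function field of the MRC base, which is not uniruled, and let $X_L$ be the generic fibre.

\smallskip
(a)$\Rightarrow$(b). By \cite[\S4]{PS1}, the base has a terminal ${\bf Q}$-factorial projective model on which all birational self-maps are isomorphisms in codimension one. By Minkowski's theorem, a subgroup of bounded index in any finite group of such maps fixes an ample numerical class. The maps fixing that class are regular and form an algebraic group. Its identity component $A_0$ is an abelian variety, since the base is not uniruled. Let $B$ be an $A_0$-equivariant resolution.

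Thus every finite subgroup of $\Bir(X)$ has a subgroup $G$ of bounded index with
$$1\to G'\to G\to G''\to1,\qquad G'\subset\Bir(X_L),\quad G''\subset A_0 .$$
If the orders of the $G''$ were bounded, $\Bir(X)$ would be Jordan, because $\Bir(X_L)$ is Jordan \cite{PS2}, \cite{B1}.

Suppose that the orders of the $G'$ were bounded. The centralizer of $G'$ in $G$ would have bounded index. It would be a central extension of an abelian group of rank $\leqslant2\dim A_0$ by a group of bounded order. Its centre would have bounded index, and again $\Bir(X)$ would be Jordan.

So both orders are unbounded. By Lemma \ref{ruled} and the remark following it, $X_L$ is ruled. Every $G''$ preserves $D(X/B)$. Hence the stabilizer of $D(X/B)$ in $A_0$ is an infinite closed subgroup. Its identity component is the required abelian variety.

\smallskip
(b)$\Rightarrow$(c). Let $A$ be the given abelian variety and $U=B\setminus D(X/B)$. Let $X$ be birational to $Y\times\PP^1$. The MRC fibration factors through $Y$, so $X_L$ is birational to $S\times\PP^1$, where $S=Y_L$ has dimension $\leqslant2$.

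By the Nishi--Matsumura theorem, $A\to{\rm Alb}(B)$ has finite kernel. Poincar\'e reducibility then gives a morphism $\psi\colon B\to A$ with
$$\psi(a\cdot b)=ma+\psi(b)$$
for some $m\geqslant1$. Composing the action with a multiplication only changes $m$.

For a variety $W$ over $U$ to which the action lifts, put
$$\varphi_W(x)=(6\psi(x))\cdot x,\qquad n=1+6m .$$
The map $(\varphi_W,\psi)\colon W\to W\times_{A,[n]}A$ is an isomorphism, with inverse $(x,a)\mapsto(-6a)\cdot x$. So it suffices to show that $\varphi_U^*S$ is birational to $S$ over $L$.

Note that $\varphi_W$ acts trivially on $H^2(W,{\bf Z}/6)$, hence on the $6$-torsion of $\Br W$. Indeed, $[6]^*$ kills the cohomology of $A$ with coefficients in ${\bf Z}/6$ in positive degrees. By the K\"unneth formula, the map $(a,x)\mapsto(6a)\cdot x$ induces the same pullback as the projection $A\times W\to W$.

If $S$ is a point, there is nothing to prove. If $S$ is a conic, its class lies in $\Am(X_L)$. It is unramified on $U$, as in the last step of the proof of Lemma \ref{red5}. So it is fixed by $\varphi_U^*$.

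Let $S$ be a surface, which we take minimal. If $K_S^2\geqslant5$, then by Lemma \ref{red5} and purity its nontrivial atoms are $6$-torsion Brauer classes on finite \'etale covers $W$ of $U$. The maps $\varphi_W$ identify them with their pullbacks by $\varphi_U$. So $\varphi_U^*S$ and $S$ have the same nontrivial atoms and are birational.

If $K_S^2\leqslant4$, then $S$ is unramified on $U$ by Theorem \ref{red}, and Lemma \ref{hom} applies. In the del Pezzo case, take for $W$ the equivariant model of $S$ itself. In the conic bundle case, $\varphi_W$ identifies the bases of the two conic bundles and their Brauer classes. This proves (c).

\smallskip
(c)$\Rightarrow$(a). This is Zarhin's construction \cite{Z}, and it needs no assumption on dimensions. Iterating (c), we see that $Y$ is birational over $A$ to its pullback by $[r]$ for every $r=n^j$. So $A[r]$ acts birationally on $Y$, lifting the translations.

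Let $\mathcal L$ be an ample line bundle on $A$. The part of the theta group of $\mathcal L^r$ lying over $A[r]$ acts faithfully on the pullback of $\mathcal L^r$ to $Y$, which is birational to $X$. Its elements of order dividing $2r$ form a finite group mapping onto $A[r]$.

The commutator pairing is $e_r(x,\phi_{\mathcal L}y)$, where $e_r$ is the Weil pairing \cite[\S23]{Mu}. Its kernel has order at most $\deg\phi_{\mathcal L}$. Hence every abelian subgroup of this finite group has index at least $r^{\dim A}/\sqrt{\deg\phi_{\mathcal L}}$, which tends to infinity. This completes the proof of the Main Theorem. \qed

\begin{corollary}
Let $X\to A$ be a smooth projective morphism onto a nonzero abelian variety, with rationally connected fibres of dimension $\leqslant3$. Then $\Bir(X)$ is Jordan if and only if $X$ is not ruled.
\end{corollary}

\begin{corollary}
Conditions {\rm(a)} and {\rm(c)} are equivalent for all varieties of dimension $\leqslant4$, and for all fivefolds whose MRC base is not an elliptic curve.
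\end{corollary}

\begin{proof}
In the cases not covered by the Main Theorem, the base is a point or a curve of genus $\geqslant2$. Then $\Bir(X)$ has a Jordan subgroup of finite index. So (a) fails, and hence so does (c).
\end{proof}

\begin{remark}
By spreading out and specialization, (a) and (c) are insensitive to extensions of algebraically closed fields. Their equivalence therefore holds over every algebraically closed field of characteristic zero.
\end{remark}

We do not know the answer to the following

\begin{question}
Does {\rm(a)} imply {\rm(c)} when the MRC fibres have dimension $\geqslant4${\rm?}
\end{question}

\end{document}
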